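\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{dfn}{Definition}
\newtheorem{prp}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\Seq}{\mathsf{Seq}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\res}{{\upharpoonright}}

\begin{document}
\title{The Borel conjecture with neither $P$-points nor $Q$-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Borel conjecture is consistent with the nonexistence of $P$-points. In our model there are no rapid filters, and hence no $Q$-points. It satisfies $\mathfrak b=\mathfrak d=\omega_2$, and the continuum can be any cardinal of uncountable cofinality above $\omega_2$. No large cardinals are used. We also observe that $\mathsf{cof}(\mathcal N)=\mathfrak c$ in every model without rapid filters.
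\end{abstract}
\maketitle

\section{Introduction}

A free ultrafilter on $\omega$ is a $P$-point if it contains a pseudointersection of each of its countable subfamilies. It is a $Q$-point if it contains a selector of each partition of $\omega$ into finite sets. A free filter is rapid if for each increasing $g\in\omega^\omega$ it contains a set $X$ with $|X\cap g(n)|\le n$ for all $n$. Every $Q$-point is rapid. The Borel conjecture says that every strong measure zero set of reals is countable.

Under $\mathsf{CH}$ there are $P$-points, $Q$-points and uncountable strong measure zero sets. Laver \cite{La} built a model of the Borel conjecture, and Miller \cite{Mi} showed that it has no rapid filters. Both results were later obtained with a large continuum by adding random reals \cite{JSW,JS}. Shelah built a model without $P$-points (see \cite{Wi}), and Chodounsk\'y and Guzm\'an \cite{CG} obtained one with a large continuum from Silver reals (see also \cite{CGV}). In the last section of \cite{Ca}, Cancino-Manr\'iquez carries these results over to maximal filters of dense sets of rationals, using one model for $p$-filters and another for $q$-filters.

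These two kinds of construction conflict with each other. If $\mathfrak d=\mathfrak c$ there is a $P$-point \cite{Ke}. If $\mathfrak d=\omega_1$, as in the models of \cite{Wi,CG,CGV}, there is a $Q$-point and the Borel conjecture fails. So a common model must satisfy $\omega_1<\mathfrak d<\mathfrak c$. Whether $P$-points and $Q$-points can be absent together is an old problem, recorded in \cite{HvM}. We remove all three kinds of objects at once.

\begin{thm}\label{main}
Assume $\mathsf{GCH}$ and let $\lambda\ge\omega_3$ be a cardinal of uncountable cofinality. There is a cardinal preserving extension in which $\mathfrak b=\mathfrak d=\omega_2$, $\mathsf{cov}(\mathcal N)=\mathfrak c=\lambda$, and:
\begin{enumerate}
\item the Borel conjecture holds;
\item there are no $P$-points;
\item there are no rapid filters, and in particular no $Q$-points.
\end{enumerate}
\end{thm}

The large value of $\mathsf{cof}(\mathcal N)$ in this model cannot be avoided.

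\begin{thm}\label{zfc}
If $\mathsf{cof}(\mathcal N)<\mathfrak c$, then there is a rapid ultrafilter.
\end{thm}

The model is built in three steps. First, without adding reals, we add $\lambda$ sets $Z_v\subseteq\omega_2$ with countable pairwise intersections. Second, we add a scale $\langle m_\alpha:\alpha<\omega_2\rangle$ by a ccc iteration of ultrafilter Laver forcing whose stems come from a coherent Suslin forest. This iteration has the Laver property. Third, we add $\lambda$ random arrays. The arrays with indices $v$ and $w$ agree on long intervals determined by $m_\alpha$ for suitable $\alpha\in Z_v\cap Z_w$. The third forcing is ccc, and each real it adds comes from a measure algebra, which lets us prove (1) and (3). A $P$-point would have to choose a modulus of convergence for each array separately, and two of the arrays will be correlated far beyond their moduli. This gives (2).

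Several ingredients are borrowed. The forcing that thins out an almost disjoint family is Baumgartner's \cite{Ba}. Coherent Suslin forests are studied in \cite{Es}, and coherent finite-to-one functions in \cite{Ko}. The iteration resembles Magidor's iteration of Prikry forcing \cite{Ma}, and our proof of its Laver property follows the pattern of Shelah's preservation theorems (see \cite{Go}). Using shifted partial sums against $P$-points is an idea from \cite{CG}. Section \ref{small} adapts arguments from \cite{La,Mi,JSW,JS}. The paper ends with Theorem \ref{zfc} and a question that our method does not settle.

\section{Preliminaries and basic notions.}

Let $\Seq$ be the set of finite increasing sequences of natural numbers. A \emph{width} is a nondecreasing unbounded function $h:\omega\to\omega\setminus\{0\}$. A slalom of width $h$ is a sequence $S$ with $|S(n)|\le h(n)$ for all $n$. It \emph{captures} $x$ if $x(n)\in S(n)$ for all $n$. A name $\dot x$ is \emph{bounded} if it is forced to belong to a ground model product of finite sets. We use the following standard facts.

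\begin{prp}[See \cite{BJ} and \cite{Bl}]\label{facts}\quad
\begin{enumerate}
\item Under $\mathsf{CH}$ there are infinitely many pairwise non-isomorphic selective ultrafilters.
\item Two finite-to-one images of an ultrafilter have a common finite-to-one image. If both are selective, they are isomorphic.
\item If $X\subseteq2^\omega$ has strong measure zero and $m\in\omega^\omega$, there are $\tau_n\in2^{m(n)}$ such that each $x\in X$ extends infinitely many $\tau_n$. It suffices to verify the Borel conjecture in $2^\omega$.
\item There is a family of $\mathsf{cof}(\mathcal N)$ slaloms of width $n+1$ such that each element of $\omega^\omega$ is captured by one of them.
\end{enumerate}
\end{prp}

\begin{dfn}
A \emph{coherent family} on a set $J$ is a set of countable partial functions from $J$ to $\omega$ such that:
\begin{enumerate}
\item any two members differ at only finitely many points of their common domain;
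\item it is closed under restrictions and under changing finitely many values;
\item every countable subset of $J$ is the domain of a member.
\end{enumerate}
It is a \emph{Suslin forest} if it is ccc when ordered by $\supseteq$.
\end{dfn}

A member of a coherent family extends to any larger countable domain. The union of two compatible members is again a member.

From now on $\kappa=\omega_2$. Elements of $\kappa$ are called \emph{labels} and elements of $\lambda$ are called \emph{vertices}, and we treat these two sets as disjoint. The \emph{color} $c(v)<4$ of a vertex is its finite part modulo $4$.

\section{A strongly almost disjoint family.}

Clauses (Z2) and (Z3) below say that the coloring of the sets $Z_v$ can be uniformized locally. Clause (Z4) is a strong failure of global uniformization.

\begin{prp}[$\mathsf{GCH}$]\label{ground}
There is a cardinal preserving extension with no new countable sequences which contains a Suslin forest $\F$ on $\kappa\cup\lambda$, a coherent family $\Theta$ of finite-to-one functions on $\lambda$, sets $Z_v\subseteq\kappa$ for $v<\lambda$, and functions $\sigma_\delta:\delta\to4$ for $\delta<\kappa$, such that:
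\begin{enumerate}
\item[(Z1)] $Z_v\cap Z_w$ is countable for $v\ne w$.
\item[(Z2)] Any two $\sigma_\delta$ differ at only finitely many points of their common domain. For all $v$ and $\delta$, only finitely many $\alpha\in Z_v\cap\delta$ have $\sigma_\delta(\alpha)\ne c(v)$.
\item[(Z3)] For each countable $A\subseteq\lambda$ there is a countable $C\subseteq\kappa$ such that, for each $\delta$, there are only finitely many pairs $(v,\alpha)$ with $v\in A$, $\alpha\in (Z_v\cap\delta)\setminus C$ and $\sigma_\delta(\alpha)\ne c(v)$.
\item[(Z4)] For each $F:\lambda\to\kappa$ there is $\alpha$ such that $\{v:\alpha\in Z_v,\ F(v)\le\alpha\}$ contains two vertices of each color.
\end{enumerate}
\end{prp}

\begin{proof}
\emph{Step 1.} A condition is a tuple $r=(\delta,S,\langle Y_v:v\in S\rangle,\sigma)$ with $\delta<\kappa$, $S\in[\lambda]^{\le\omega_1}$, $Y_v\subseteq\delta$ and $\sigma:\delta\to4$. Call $(v,\alpha)$ \emph{wrong} if $\alpha\in Y_v$ and $\sigma(\alpha)\ne c(v)$. We require that each $v$ occurs in only finitely many wrong pairs. Put $r'\le r$ if:
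\begin{itemize}
\item $\delta'\ge\delta$, $S'\supseteq S$, and $Y'_v\cap\delta=Y_v$ for $v\in S$;
\item $\sigma'\res\delta$ differs from $\sigma$ at only finitely many points;
\item the sets $Y'_v\setminus\delta$, for $v\in S$, are pairwise disjoint;
\item $r'$ has only finitely many wrong pairs $(v,\alpha)$ with $v\in S$ and $\alpha\ge\delta$.
\end{itemize}
Call the extension \emph{strict} if $\sigma'\supseteq\sigma$ and there are no such wrong pairs. A finite change of $\sigma'$ gives an equivalent condition, so every extension is equivalent to a strict one. The union of a chain of fewer than $\omega_2$ strict extensions is a condition that strictly extends all of them. Hence no $\omega_1$-sequences are added.

By $\mathsf{GCH}$, any $\omega_3$ conditions include $\omega_3$ whose sets $S$ form a $\Delta$-system and which have the same $\delta$, the same $\sigma$, and the same $Y_v$ on the root. Any finite union of these extends each of its terms. So the forcing is $\omega_3$-cc.

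The generic filter gives sets $Y_v\subseteq\kappa$. Let $\sigma_\delta$ be the restriction to $\delta$ of the last coordinate of some sufficiently long condition in the filter. Then (Z2) holds for the $Y_v$. For each countable $A$ there is $\delta_A$ such that the sets $Y_v\setminus\delta_A$, $v\in A$, are disjoint and contribute only finitely many wrong pairs for each $\sigma_\delta$.

We claim that (Z4) holds for the $Y_v$, with arbitrarily large $\alpha$. Fix $r$ and a name $\dot F$. For each limit $\xi<\omega_3$ take $r_\xi\le r$ which has $\xi,\dots,\xi+3$ among its vertices and decides $\dot F$ on them, with values below its $\delta$. Refine as above and pick eight $r_\xi$ whose four distinguished vertices lie outside the root. Choose one distinguished vertex from each, so that every color occurs twice. In the union of the eight conditions, add the new label $\delta$ to the eight chosen sets $Y_v$ and put $\sigma(\delta)=0$. This extends each of the eight conditions, because each contains only one chosen vertex. The claim follows.

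\emph{Step 2.} Now force with countable families $\langle z_v:v\in A\rangle$ of countable sets $z_v\subseteq Y_v$. An extension may enlarge $A$ and the $z_v$, but not $z_v\cap z_w$ for distinct $v,w\in A$. This forcing is $\sigma$-closed.

Given $\omega_2$ conditions, by $\mathsf{CH}$ we may assume that the sets $A$ and the sets $\bigcup_v z_v$ form $\Delta$-systems, with roots $R$ and $R'$. We may also assume that for $v\in R$ the trace of $z_v$ on $R'\cup\bigcup\{Y_u\cap Y_w:u\ne w\in R\}$ is constant, since this set has size at most $\omega_1$. Then any two of the conditions are compatible. So the forcing is $\omega_2$-cc.

Let $Z_v$ be the generic union of the $z_v$. Clauses (Z1) and (Z2) are clear. For (Z3), let $C$ contain $Z_v\cap Z_w$ for distinct $v,w\in A$, and all labels that form a wrong pair for $\sigma_{\delta_A}$ with a vertex of $A$. For (Z4), the chain condition lets us assume that $F$ belongs to the model of Step 1. Given a condition with domain $A$, take $\alpha\ge\delta_A$ and eight vertices witnessing (Z4) for the $Y_v$. At most one of them is in $A$, so we may add $\alpha$ to all eight sets $z_v$.

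\emph{Step 3.} Order countable partial functions by letting $g\le f$ if $\dom g\supseteq\dom f$ and $g\res\dom f$ differs from $f$ at only finitely many points. Force first with the finite-to-one functions from $\lambda$ to $\omega$, and then with all functions from $\kappa\cup\lambda$ to $\omega$. Let $\Theta$ and $\F$ be the generic filters. Both forcings are $\omega_2$-cc by $\mathsf{CH}$. They are $\sigma$-closed: below a decreasing sequence $\langle f_n\rangle$, use $\max(f_n,n)$ on $\dom f_n\setminus\dom f_{n-1}$. So (Z1)--(Z4) are preserved.

To see that $\F$ is ccc, let $\dot D$ name a maximal antichain of $\F$ and let $f_0$ be a condition. Write $f[e]$ for $f$ overwritten by a finite function $e$. Suppose $f_n$ is given and $\dom e\subseteq\dom f_n$. Since $f_n$ forces $f_n[e]\in\F$, there are $h_e$ and $g\supseteq f_n[e]\cup h_e$ with $g\Vdash h_e\in\dot D$. Restoring the values of $f_n$ on $\dom e$ gives $f_{n+1}\supseteq f_n$ equivalent to $g$. By bookkeeping we treat every $e$ whose domain is contained in that of $f=\bigcup_n f_n$. Then $f$ forces that each member of $\F$ is compatible with some $f[e]\supseteq h_e$. So $f$ forces $\dot D$ to be countable.
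\end{proof}

From now on $V$ is this extension. It satisfies $\mathsf{CH}$ and $\lambda^\omega=\lambda$. For $f\in\F$ and a label $\alpha$, we read $f(\alpha)$ as a code for an element of $\Seq$. For a vertex $v$, we read $f(v)$ as a code for a subset of $\omega\times\omega$ that is a finite union of singletons and sets $\{n\}\times\omega$.

\section{Iterating along a Suslin forest.}

Let $\vec U=\langle U_t:t\in\Seq\rangle$ be pairwise non-isomorphic selective ultrafilters. Conditions of $\mathbb L(\vec U)$ are pairs $(s,\vec A)$, with a stem $s\in\Seq$ and $A_t\in U_t$ for all $t$. An extension shrinks the $A_t$ and lengthens $s$ to some $s'$ with $s'(j)\in A_{s'\res j}$ for each new $j$. Let $m$ be the generic real. For any $\vec A$ in the ground model, $m(j)\in A_{m\res j}$ for almost all $j$. Write $s\Vdash^*\varphi$ if some condition with stem $s$ forces $\varphi$.

\begin{lemma}\label{one}
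Let $s\in\Seq$.
\begin{enumerate}
\item For each $\varphi$, either $s\Vdash^*\varphi$ or $s\Vdash^*\neg\varphi$.
\item For each bounded $\dot x$ and width $h$, there is a slalom $S$ of width $h$ such that $s\Vdash^*$ ``$S$ captures $\dot x$''.
\item If $t\Vdash^*\varphi_t$ for all $t$, then $\varphi_{m\res n}$ holds for almost all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $t\Vdash^*\varphi$ if and only if $t^\frown k\Vdash^*\varphi$ for $U_t$-most $k$. So if (1) failed, there would be a condition with stem $s$ having no extension that decides $\varphi$.

(2) Define $x_t$ by $t\Vdash^*\dot x(n)=x_t(n)$. Then $x_t=\lim_{k\to U_t}x_{t^\frown k}$. Choose nondecreasing unbounded $h_t:\omega\to\omega$ with $\sum_t h_t(n)<h(n)$. By selectivity there are $A_t\in U_t$ such that, for each $n$, at most $h_t(n)$ elements $k\in A_t$ have $x_{t^\frown k}(n)\ne x_t(n)$. Let $S(n)$ be the set of all $x_t(n)$, where $t$ is the stem of an extension of $(s,\vec A)$.

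(3) Let $(t,\vec A^t)$ force $\varphi_t$, and apply genericity to $A_u=\bigcap_{t\subseteq u}A^t_u$.
\end{proof}

\begin{dfn}
For $\gamma\le\kappa$, a condition $p\in\PP_\gamma$ is a sequence $\langle(f(\alpha),\dot A^\alpha):\alpha\in\dom f\rangle$, where $f\in\F$, $\dom f\subseteq\gamma$, and each $p(\alpha)$ is a $\PP_\alpha$-name for a condition of $\mathbb L(\vec U^\alpha)$. Here $\vec U^\alpha$ is a $\PP_\alpha$-name for a system of ultrafilters as above. We call $f$ the \emph{stem} of $p$. Put $q\le p$ if $\dom q\supseteq\dom p$ and $q\res\alpha\Vdash q(\alpha)\le p(\alpha)$ for all $\alpha\in\dom p$.
\end{dfn}

By coherence, an extension lengthens only finitely many $f(\alpha)$. Conditions with compatible stems are compatible, so $\PP_\gamma$ is ccc. As usual, $\PP_\beta$ is a complete suborder of $\PP_\gamma$ for $\beta\le\gamma$, and $\PP_{\alpha+1}$ is equivalent to $\PP_\alpha*\mathbb L(\vec U^\alpha)$. Let $V_\gamma$ be the extension by $\PP_\gamma$, and let $m_\alpha$ be the generic real at $\alpha$.

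For $\alpha<\kappa$, counting names shows that $V_\alpha\models\mathsf{CH}$, so $\vec U^\alpha$ exists. If $\gamma$ has uncountable cofinality, each real of $V_\gamma$ appears at an earlier stage. Hence $\langle m_\alpha:\alpha<\kappa\rangle$ is a scale in $V_\kappa$.

Let $\F_{\beta\gamma}$ be the set of members of $\F$ with domain inside $[\beta,\gamma)$. In $V_\beta$, the quotient of $\PP_\gamma$ is equivalent to the iteration $\PP_{\beta\gamma}$ defined in the same way from $\F_{\beta\gamma}$. For this forcing, write $f\Vdash^*\varphi$ if some condition with stem $f$ forces $\varphi$. This relation is preserved by enlarging $f$ and is closed under finite conjunctions. For $\beta\le\eta\le\gamma$ we have:
\begin{enumerate}
\item[(a)] $f\Vdash^*\varphi$ if and only if $f\res\eta\Vdash^*$ ``$f\res[\eta,\gamma)\Vdash^*\varphi$''.
\item[(b)] Let $\dot D$ be a $\PP_{\beta\eta}$-name for a subset of $\F_{\eta\gamma}$ closed under extensions. Then each sufficiently large $g\in\F_{\eta\gamma}$ is forced either to lie in $\dot D$ or to have no extension in $\dot D$.
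\end{enumerate}
Here \emph{sufficiently large} means that the domain includes a certain countable set. Fact (a) follows by mixing the names $\dot A^\alpha$. For (b), note that $\PP_\eta\times\F_{\eta\gamma}$ is ccc. So a maximal antichain inside $\dot D$ is countable, and one countable set is forced to cover the domains of its members. A function defined on this set extends every member that it is compatible with.

\begin{lemma}\label{laver}
Let $\beta\le\gamma\le\kappa$. In $V_\beta$, let $\varphi$ be a sentence and $\dot x$ a bounded name for $\PP_{\beta\gamma}$, and let $h$ be a width. Then for every sufficiently large stem $f$:
\begin{enumerate}
\item $f\Vdash^*\varphi$ or $f\Vdash^*\neg\varphi$;
\item $f\Vdash^*$ ``$S$ captures $\dot x$'' for some slalom $S\in V_\beta$ of width $h$.
\end{enumerate}
In particular, $V_\gamma$ has the Laver property over $V_\beta$.
\end{lemma}

\begin{proof}
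By (b) it suffices to find a dense set of such stems. We use induction on $\gamma$, for all $\beta$ at once. If $\gamma$ has uncountable cofinality, then $\dot x$ and the truth value of $\varphi$ belong to an earlier stage.

Let $\gamma=\eta+1$. For each $s\in\Seq$, apply Lemma \ref{one} in $V_\eta$ with width $\lfloor\sqrt h\rfloor$. Then apply the induction hypothesis, with the same width, to the resulting decision and slalom, and use (a).

Finally let $\beta=\gamma_0<\gamma_1<\cdots$ converge to $\gamma$. Write $f_l=f\res[\gamma_l,\gamma_{l+1})$ and $f_{\ge l}=f\res[\gamma_l,\gamma)$.

(1) Put $\varphi^0=\varphi$ and $\varphi^1=\neg\varphi$. By (b), take $f$ so large that the following is forced for all $l$ and $i$: if some $g\supseteq f_{\ge l}$ has $g\Vdash^*\varphi^i$ over $V_{\gamma_l}$, then $f_{\ge l}\Vdash^*\varphi^i$. Let $\psi^i_l$ be the statement $f_{\ge l}\Vdash^*\varphi^i$ of $V_{\gamma_l}$. By induction and (b), there is $g\supseteq f$ such that each $g_l$ is forced to decide both $\psi^i_{l+1}$ in the sense of $\Vdash^*$. If $g_l\Vdash^*\psi^i_{l+1}$, then $\psi^i_l$ holds by (a).

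Suppose that both $\psi^i_0$ fail. Choosing a condition on each interval $[\gamma_l,\gamma_{l+1})$ in turn, we get $q$ with stem $g$ which forces every $\psi^i_l$ to fail. Let $r\le q$ force some $\varphi^i$. For large $l$ the stem of $r$ includes $f_{\ge l}$, so $r\res\gamma_l$ forces $\psi^i_l$. This is a contradiction.

(2) By (1) and (b), take $f$ so large that in each $V_{\gamma_l}$ there is $x_l$ with $f_{\ge l}\Vdash^*\dot x(n)=x_l(n)$ for all $n$. By (a), $f_l\Vdash^*\dot x_{l+1}(n)=x_l(n)$ for each $n$.

Put $k=\lfloor h^{1/3}\rfloor$. By induction there is $g\supseteq f$ such that, in each $V_{\gamma_l}$, $g_l\Vdash^*$ ``$S_l$ captures $\dot x_{l+1}$'' for some $S_l$ of width $k$. We may take the names $\dot S_l$ to be bounded. By induction and the ccc, there are slaloms $T_i\in V_\beta$ of width $k^2$, for $i<\omega$, such that each $S_l$ is forced to be pointwise contained in some $T_i$. Put
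\[S(n)=\{x_0(n)\}\cup\bigcup_{i<k(n)-1}T_i(n).\]
This slalom has width $h$, and for each $l$ we have $S_l(n)\subseteq S(n)$ for almost all $n$.

If $S$ captures $x_l$, then $g_l\Vdash^*$ ``$S$ captures $\dot x_{l+1}$'', because we can also force $\dot x_{l+1}(n)=x_l(n)$ at the finitely many exceptional $n$. So some condition with stem $g$ forces that $S$ captures every $\dot x_l$. For each $l$, take a condition with stem $f_{\ge l}$ forcing $\dot x(l)=\dot x_l(l)$. Each coordinate is in the domain of only finitely many of these. So all these conditions have a common extension with stem $g$, and it forces that $S$ captures $\dot x$.
\end{proof}

For a label $\alpha$ and $j<\omega$, put
\[n_\alpha(j)=2^{m_\alpha(j)}+2^{m_\alpha(j+1)},\qquad J_\alpha(j)=(m_\alpha(j+2),m_\alpha(j+3)].\]
Given a stem $f$, call $(\alpha,j)$ \emph{late} if $\alpha\in\dom f$ and $j\ge|f(\alpha)|$.

\begin{lemma}\label{late}
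Let $f$ be a stem. For $\alpha\in\dom f$, let $\dot d_\alpha$ be a $\PP_\alpha$-name for a function from $\Seq$ to $\omega$. In $V_\kappa$, each of the following holds with finitely many exceptions:
\begin{enumerate}
\item $f(\alpha)\subseteq m_\alpha$ for $\alpha\in\dom f$;
\item $m_\alpha(j)>d_\alpha(m_\alpha\res j)$ for late $(\alpha,j)$;
\item $n_\alpha(j)\ne n_\beta(j')$ for distinct late pairs.
\end{enumerate}
Every condition with stem $f$ has an extension with stem $f$ forcing that there are no exceptions. Also, $(\alpha,j)\mapsto m_\alpha(j)$ is finite-to-one on late pairs.
\end{lemma}

\begin{proof}
Any condition can be extended so that its domain includes $\dom f$ and $\min A^\alpha_t>d_\alpha(t)$ for all $\alpha\in\dom f$ and all $t$. Its stem differs from $f$ at only finitely many points. This gives (1) and (2). Taking the $d_\alpha$ to be distinct constants gives the last assertion.

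For (3), let $d_\beta(t)$ bound $m_\alpha(j+1)$ for the finitely many late $(\alpha,j)$ with $\alpha<\beta$ and $m_\alpha(j)\le\max t$, and apply (2).
\end{proof}

\section{Gluing measure algebras.}

We work in $V_\kappa$. A \emph{position} is a triple $(v,n,k)\in\lambda\times\omega\times\omega$. It has \emph{time} $k$ and lies in the \emph{column} $(v,n)$, whose \emph{number} is $n$. For countable $A\subseteq\lambda$, let $\Omega_A$ be the compact group of all $r$ that assign an element $r(v,n,k)\in\mathbb Z/2^n\mathbb Z$ to each position with $v\in A$.

\begin{dfn}
A pair $(A,C)\in V$ of countable sets is \emph{closed} if $C$ is as in (Z3) for $A$, and $Z_v\cap Z_w\subseteq C$ for distinct $v,w\in A$. A \emph{scheme} on $(A,C)$ is a triple $\mathbf s=(f,\sigma,\theta)$, where $f\in\F$ has domain $A\cup C$, $\theta\in\Theta$ has domain $A$, and $\sigma:C\to4$ differs at only finitely many points from $\sigma_\delta\res C$ whenever $C\subseteq\delta$.

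A \emph{claim} of $\mathbf s$ is a triple $(v,\alpha,j)$ such that $v\in A$, $\alpha\in Z_v\cap C$, $j\equiv c(v)\pmod4$, $\theta(v)<m_\alpha(j+3)$, and one of the following holds:
\begin{enumerate}
\item $j\ge|f(\alpha)|$, and then the claim is \emph{late};
\item $j<|f(\alpha)|\le j+3$ and $\sigma(\alpha)\ne c(v)$, and then it is \emph{early}.
\end{enumerate}
The claim lies in the column $(v,n_\alpha(j))$. It \emph{covers} the positions of this column whose time is in $J_\alpha(j)$. The claim with the least label in a column is the \emph{winner} of the column.

A position $(v,n,k)$ is \emph{blocked} if $(n,k)\in f(v)$. Two unblocked positions $(v,n,k)$ and $(w,n,k)$ are \emph{linked} if they are covered by winners with the same label. Let $\mu_{\mathbf s}$ be the Haar measure on the group of all $r\in\Omega_A$ that take equal values at linked positions.
\end{dfn}

So the links generate an equivalence relation with finite classes, and under $\mu_{\mathbf s}$ the classes get independent uniform values. There are countably many schemes on a closed pair. By (Z2), each vertex has only finitely many early claims.

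\begin{lemma}\label{schemes}
Let $\mathbf s$ be a scheme on $(A,C)$.
\begin{enumerate}
\item If $\mathbf s'$ is obtained by also blocking a finite set $T$ of positions, then $\mu_{\mathbf s}\le c_T\mu_{\mathbf s'}$, where $c_T$ depends only on $T$. Blocking a column has the same effect as blocking a finite set.
\item The links of any other scheme on $(A,C)$ differ from those of $\mathbf s$ by a finite set.
\item Suppose $\mathbf s$ is the restriction of a scheme $\mathbf t$ on a larger closed pair. Call a claim of $\mathbf t$ at a vertex of $A$ \emph{outer} if its label is not in $C$. Then only finitely many columns contain both an outer claim and a claim of $\mathbf s$. Hence the links of $\mathbf t$ inside $A$ differ from those of $\mathbf s$ by a finite set.
\item If $v\in A$ and $\alpha\in Z_v\cap C$, then for almost all $j\equiv c(v)\pmod4$ the triple $(v,\alpha,j)$ is the winner of a column with no blocked positions.
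\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first group is a subgroup of the second, of index at most $\prod_{(v,n,k)\in T}2^n$. A winner covers only finitely many positions.

(2) Each pair $(\alpha,j)$ occurs in finitely many claims, since $\theta$ is finite-to-one. So changing $f(\alpha)$ or $\sigma(\alpha)$ changes finitely many claims. In every claim the pair $(\alpha,j+3)$ is late, so by Lemma \ref{late} changing $\theta(v)$ also changes finitely many claims. Changing $f(v)$ affects finitely many columns.

(3) By (Z3), only finitely many outer claims are early. By Lemma \ref{late}(3), only finitely many columns contain two late claims.

It remains to compare late outer claims with early claims of $\mathbf s$. A label $\alpha\notin C$ belongs to $Z_v$ for at most one $v\in A$. Let $d_\alpha$ be a constant bounding the entries of $f(\alpha')$ for the finitely many $\alpha'\in Z_v\cap C$ with $\sigma(\alpha')\ne c(v)$. If a late claim $(v,\alpha,j)$ shares its column with an early claim $(v,\alpha',j')$, then $m_\alpha(j)=m_{\alpha'}(j')$. So either $m_\alpha(j)\le d_\alpha$ or $f(\alpha')\not\subseteq m_{\alpha'}$. By Lemma \ref{late}, this happens finitely often. The last assertion follows because an outer claim never links two vertices of $A$.

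(4) This follows from Lemma \ref{late}(3), since $v$ has finitely many early claims and $f(v)$ meets finitely many columns.
\end{proof}

Call a Borel subset of $\Omega_A$ \emph{null} if it is null for every scheme on $(A,C)$. By (1) and (2), it is enough to consider the schemes obtained from any fixed one by blocking finite sets. Let $\BB_A$ be the algebra of Borel sets modulo null sets. It is a measure algebra, since we can take a weighted sum of the countably many $\mu_{\mathbf s}$.

In the situation of (3), after blocking a suitable finite set in both schemes, $\mu_{\mathbf t}$ projects to $\mu_{\mathbf s}$. So $\BB_A$ does not depend on $C$, and for $A\subseteq A'$ the projection makes $\BB_A$ a complete subalgebra of $\BB_{A'}$. Put
\[\BB=\bigcup\{\BB_A:A\in[\lambda]^\omega\cap V\}.\]
The following is the main result of this section.

\begin{thm}\label{ccc}
$\BB$ is ccc in $V_\kappa$.
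\end{thm}

\begin{proof}
Work in $V$. Suppose $p$ forces that $\dot b_i$, for $i<\omega_1$, are pairwise disjoint and nonzero. Choose $p_i\le p$ and $A_i$ with $p_i\Vdash\dot b_i\in\BB_{A_i}$. Choose $\delta$ so that each finite union of the $A_i$ forms a closed pair with some subset of $\delta$, and put $\sigma=\sigma_\delta$. All schemes below use restrictions of this $\sigma$. Choose $C_i\subseteq\delta$ such that $(A_i,C_i)$ is closed and
\begin{equation}\label{home}
v\in A_i,\quad\alpha\in Z_v\cap\delta,\quad\sigma(\alpha)\ne c(v)\quad\Longrightarrow\quad\alpha\in C_i.
\end{equation}

\emph{Step 1.} We find $q_i\le p_i$, a rational $\varepsilon_i>0$, and a scheme $\mathbf s_i=(f_i,\sigma\res C_i,\theta_i)$ on $(A_i,C_i)$, such that $q_i\Vdash\mu_{\mathbf s_i}(\dot b_i)>\varepsilon_i$ and the stem of $q_i$ includes $f_i\res C_i$.

We may assume $C_i\subseteq\dom p_i$. Start with a scheme that agrees on $C_i$ with the stem of $p_i$. Some $q\le p_i$ forces $\mu_{\mathbf s}(\dot b_i)>\varepsilon$, for a fixed $\varepsilon>0$ and a fixed $\mathbf s$ obtained from this scheme by blocking a finite set.

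Let $f'$ denote the stem of $q$. Call $\alpha\in C_i$ \emph{bad} if $f'(\alpha)$ is longer than it is in $p_i$ and $|f'(\alpha)|\not\equiv\sigma(\alpha)\pmod4$. There are finitely many bad labels. We can repair the largest one by lengthening its stem, which requires changing $q$ only at that label and below it. The largest bad label then decreases. So after finitely many repairs, $q$ has no bad labels.

Now replace the stems of $\mathbf s$ by $f'\res C_i$. No claims are gained. Every claim $(v,\alpha,j)$ that is lost satisfies
\[j+3<|f'(\alpha)|.\]
If $\sigma(\alpha)\ne c(v)$, this is immediate. If $\sigma(\alpha)=c(v)$, it holds because $j<|f'(\alpha)|$ and these two numbers are congruent modulo $4$. Thus $f'$ determines the finitely many lost claims and all the positions they cover.

By Lemma \ref{laver}(1), there is $q_i\le q$ whose stem includes $f'$ and which decides which lost claims were winners. Let $\mathbf s_i$ be the scheme with the new stems in which the columns of the lost winners are also blocked. Then $q_i$ forces that the links of $\mathbf s_i$ are those of $\mathbf s$ with a fixed finite set $T$ blocked. By Lemma \ref{schemes}(1), any positive rational $\varepsilon_i\le\varepsilon/c_T$ works.

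\emph{Step 2.} We may assume that all $\varepsilon_i$ equal the same $\varepsilon$. Let $g_i\in\F$ be the union of $f_i$ and the stem of $q_i$. Since $\F$ is ccc, some member of $\F$ forces that uncountably many $i$ have $g_i$ in the generic filter. So there is a finite $I$, with $|I|>1/\varepsilon$, such that the $g_i$ for $i\in I$ have a common extension $g\in\F$.

Put $A=\bigcup_{i\in I}A_i$. Take $C\subseteq\delta$ including these $C_i$ such that $(A,C)$ is closed, and assume $\dom g\supseteq A\cup C$. Take $\theta\in\Theta$ with domain $A$, and let $\mathbf t=(g\res(A\cup C),\sigma\res C,\theta)$. By Lemma \ref{late}, there is a common extension $q$ of the $q_i$, $i\in I$, with stem $g\res\kappa$, which forces the following for late pairs $(\alpha,j)$ with $\alpha\in C$:
\begin{itemize}
\item the numbers $n_\alpha(j)$ are distinct;
\item $m_\alpha(j)$ exceeds $\theta(v)$ and $\theta_i(v)$ whenever these two differ;
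\item if $v\in A_i$ and $\alpha\in Z_v\setminus C_i$, then $m_\alpha(j)$ exceeds all entries of $g(\alpha')$ for each $\alpha'\in Z_v\cap C$ with $\sigma(\alpha')\ne c(v)$.
\end{itemize}
For each $\alpha$, the last two items impose only finitely many lower bounds.

Fix $i\in I$ and work below $q$. By the second item, the claims of $\mathbf t$ with vertex in $A_i$ and label in $C_i$ are exactly those of $\mathbf s_i$. The other claims at vertices of $A_i$ are late by \eqref{home}. By the first and third items, they share no column with a claim of $\mathbf s_i$. They also link no two vertices of $A_i$. So $\mu_{\mathbf t}$ projects exactly to $\mu_{\mathbf s_i}$.

Hence $q$ forces $\mu_{\mathbf t}(\dot b_i)>\varepsilon$ for all $i\in I$. Since $|I|>1/\varepsilon$, these sets are not pairwise disjoint.
\end{proof}

It follows that $\BB$ is complete and that each $\BB$-name for a real is a $\BB_A$-name for some $A$. Our final model $W$ is the extension of $V_\kappa$ by $\BB$. We write $r$ for the generic assignment of values to positions.

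\section{Killing $P$-points.}

\begin{prp}\label{nop}
There are no $P$-points in $W$.
\end{prp}

\begin{proof}
Put $x_v(n,k)=\sum_{l\le k}r(v,n,l)\in\mathbb Z/2^n\mathbb Z$. Suppose $b\in\BB$ forces that $\dot{\mathcal U}$ is a $P$-point. For each $v$ choose names $\dot y_v$, $\dot g_v$ and $\dot X_v$ such that $b$ forces $\dot X_v\in\dot{\mathcal U}$ and
\[x_v(n,k)=\dot y_v(n)\quad\text{whenever }k\in\dot X_v\text{ and }k\ge\dot g_v(n).\]
These are $\BB_{A_v}$-names for some $A_v\ni v$. By approximation in measure and the Borel--Cantelli lemma, there are $\phi_v\in\omega^\omega\cap V_\kappa$ and functions $\psi_{v,n}$ on $\Omega_{A_v}$ such that:
\begin{itemize}
\item $\psi_{v,n}$ depends on finitely many positions, all with time below $\phi_v(n)$;
\item it is forced that $\dot y_v(n)=\psi_{v,n}(r)$ and $\dot g_v(n)\le\phi_v(n)$ for almost all $n$.
\end{itemize}
Since $\PP_\kappa$ is ccc, there is $F\in V$ with $\phi_v\in V_{F(v)}$ for all $v$. By (Z4) there are $\alpha$ and, for each $i<4$, distinct vertices $v_i,w_i$ of color $i$ such that $\alpha\in Z_{v_i}\cap Z_{w_i}$ and $\phi_{v_i},\phi_{w_i}\in V_\alpha$.

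Fix $i$ and write $v=v_i$, $w=w_i$. Let $\mathbf s$ be any scheme whose vertex set is $A_v\cup A_w$. Let $j\equiv i\pmod4$ be large, and put $n=n_\alpha(j)$ and $t=m_\alpha(j+2)$. By genericity, $t>\phi_v(n),\phi_w(n)$. By Lemma \ref{schemes}(4), the positions $(v,n,k)$ and $(w,n,k)$ are linked for all $k\in J_\alpha(j)$. So on this interval $x_v(n,k)-x_w(n,k)$ has the constant value $d_j=x_v(n,t)-x_w(n,t)$.

The position $(v,n,t)$ is linked to no other position, and neither $\psi_{v,n}$ nor $\psi_{w,n}$ depends on it. Therefore
\[\mu_{\mathbf s}\bigl(d_j=\psi_{v,n}-\psi_{w,n}\bigr)=2^{-n}.\]
These probabilities are summable over $j$. Since $\mathbf s$ was arbitrary, it is forced that $d_j\ne\dot y_v(n)-\dot y_w(n)$ for almost all $j\equiv i\pmod4$. So $b$ forces that $\dot X_v\cap\dot X_w$ misses $J_\alpha(j)$ for almost all such $j$.

The intervals $J_\alpha(j)$ cover a cofinite set. Hence $b$ forces that $\bigcap_{i<4}(\dot X_{v_i}\cap\dot X_{w_i})$ is finite, a contradiction.
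\end{proof}

\section{Rapid filters and strong measure zero sets.}\label{small}

\begin{lemma}\label{cover}
Let $\alpha<\kappa$ and $m=m_\alpha$. Let $\dot X$ be a $\BB$-name forced to satisfy $|\dot X\cap m(n)|\le n$ for all $n$. There is a sequence $\langle D_s:s\in\Seq\rangle\in V_\alpha$ of pairwise disjoint sets such that, for every $l$, it is forced that $\dot X\subseteq^*\bigcup_{n\ge l}D_{m\res n}$.
\end{lemma}

\begin{proof}
Take a strictly positive probability measure on an algebra $\BB_A$ supporting $\dot X$, and let $w(k)$ be the probability that $k\in\dot X$. Then $\sum_{k<m(n)}w(k)\le n$. Let $Q_n$ be the set of $k<m(n)$ at which the partial sums of $w$ reach a new multiple of $2^{-n}$. Then $|Q_n|\le n2^n$, and every subinterval of $m(n)$ that misses $Q_n$ has weight below $2^{-n}$.

By the Laver property there is $\langle R_n\rangle\in V_{\alpha+1}$ with $Q_n\subseteq R_n\subseteq m(n)$ and $|R_n|\le(n+1)n2^n$. By Lemma \ref{one} there is $\langle R(t):t\in\Seq\rangle\in V_\alpha$, with the same bound when $|t|=n+1$, such that $R_n=R(m\res(n+1))$ for almost all $n$.

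Work in $V_\alpha$. For each $s$, only finitely many numbers belong to $R(s^\frown k)$ for $U_s$-most $k$. Let $u(s)$ bound these numbers and the entries of $s$. Put
\[\ell(s^\frown k)=\min\bigl(\{k\}\cup\{i\in R(s^\frown k):i>u(s)\}\bigr),\qquad I_t=[\ell(t),u(t)].\]
For almost all $n$, the gap between $I_{m\res n}$ and $I_{m\res(n+1)}$ misses $Q_n$. By the Borel--Cantelli lemma, it is forced that $\dot X\subseteq^*\bigcup_{n>0}I_{m\res n}$.

Let $\mathcal G_s$ be the filter of sets that include $I_{s^\frown k}$ for $U_s$-most $k$. Since $\ell(s^\frown k)\to\infty$ along $U_s$, this is a free $p$-filter. By selectivity, the intervals $I_{s^\frown k}$ are pairwise disjoint for $k$ in some member of $U_s$. So $U_s$ is a finite-to-one image of every ultrafilter extending $\mathcal G_s$. By Proposition \ref{facts}(2), $\mathcal G_s$ and $\mathcal G_{s'}$ contain disjoint sets whenever $s\ne s'$. As these are countably many $p$-filters, we can choose pairwise disjoint $D_s\in\mathcal G_s$. By genericity, $I_{m\res(n+1)}\subseteq D_{m\res n}$ for almost all $n$.
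\end{proof}

\begin{prp}\label{noq}
There are no rapid filters in $W$.
\end{prp}

\begin{proof}
Otherwise there are names $\dot X_\alpha$ as in Lemma \ref{cover}, for $\alpha<\kappa$, which some condition forces to lie in one free filter. If $\alpha$ has cofinality $\omega_1$, the corresponding sequence $\langle D_s\rangle$ belongs to $V_\beta$ for some $\beta<\alpha$. By the pressing down lemma and $\mathsf{CH}$ in $V_\beta$, two labels $\alpha\ne\alpha'$ have the same sequence. Since $m_\alpha\ne m_{\alpha'}$, the set $\dot X_\alpha\cap\dot X_{\alpha'}$ is forced to be finite.
\end{proof}

For the Borel conjecture, we first treat reals that come from a single probability space coded in $V_\alpha$.

\begin{lemma}\label{core}
Let $\alpha<\kappa$ and $m=m_\alpha$. In $V_\kappa$, let $y$ be a sequence of independent random variables, uniformly distributed on finite sets which form a sequence in $V_\alpha$. Let $\tau_n\in2^{m(n)}$ be random variables on the same probability space. There are Borel functions $\Psi_l$, for $l<\omega$, with the following property. For each Borel function $\Psi$ into $2^\omega$ coded in $V_\alpha$, almost surely, if $\Psi(y)$ extends infinitely many $\tau_n$, then $\Psi(y)=\Psi_l(y)$ for some $l$.
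\end{lemma}

\begin{proof}
Let $K_n(u,\tau)$ be the probability that $\tau_n=\tau$ given $y\res m(n+1)=u$, rounded up to a multiple of $2^{-m(n)}$. The rows of $K_n$ sum to at most $2$. Apply the Laver property over $V_{\alpha+1}$ with width $n+1$, add up the candidates, and use Lemma \ref{one}. We get a family of nonnegative matrices $K_t$ in $V_\alpha$, with row sums at most $2(n+1)$ when $|t|=n+2$, such that $K_n\le K_{m\res(n+2)}$ for almost all $n$.

Work in $V_\alpha$. A \emph{piece} is a Borel function $\Psi$ into $2^\omega$ restricted to a Borel set $E$. Two pieces are \emph{disjoint} if they agree only on a null set. For $|s|=n$ and $t=s^\frown k^\frown k'$, put
\[w_t(\Psi\res E)=\int_E K_t(y\res k',\Psi(y)\res k)\,dy,\qquad \bar w_s=\lim_{k\to U_s}\ \lim_{k'\to U_{s^\frown k}}w_{s^\frown k^\frown k'}.\]
The probability that two disjoint pieces agree up to $k$ tends to $0$ as $k\to\infty$. So the sum of $\bar w_s$ over any family of disjoint pieces is at most $2(n+1)$. Take a maximal disjoint family of pieces, each having $\bar w_s>0$ for some $s$. It is countable. Let the $\Psi_l$ be its functions.

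Given $\Psi$, let $E$ be the set where it differs from all $\Psi_l$. By maximality, $\bar w_s(\Psi\res E)=0$ for all $s$. By genericity, the following hold for almost all $n$. First, $w_{m\res(n+2)}(\Psi\res E)<2^{-n}$. Second, outside a set of probability $2^{-n}$, the pair $(1_E(y),\Psi(y)\res m(n))$ agrees with a function of $y\res m(n+1)$. For these $n$,
\[\Pr\bigl(y\in E\text{ and }\tau_n\subseteq\Psi(y)\bigr)\le(2n+4)2^{-n}.\]
The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{prp}\label{bc}
The Borel conjecture holds in $W$.
\end{prp}

\begin{proof}
Let $x_i=\Phi_i(r\res A_i)\in2^\omega$ for $i<\omega_1$, where the $\Phi_i$ are Borel functions from $V_\kappa$. Put $S=\bigcup_iA_i$. Choose $\alpha$ such that:
\begin{itemize}
\item each $\Phi_i$ is coded in $V_\alpha$;
\item each $A_i$ forms a closed pair with a subset of $\alpha$;
\item $Z_v\cap Z_w\subseteq\alpha$ for distinct $v,w\in S$.
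\end{itemize}
Put $m=m_\alpha$. Call labels below $\alpha$ \emph{low} and the others \emph{high}, and use the same words for claims. A high label links no two vertices of $S$. The set of low winners of any scheme belongs to $V_\alpha$, because the least label wins.

Let $\tau_n\in2^{m(n)}$ be Borel functions of $r\res A$, where $(A,C)$ is closed. By Proposition \ref{facts}(3), it suffices to show that the reals $x_i$ extending infinitely many $\tau_n$ are forced to form a countable set.

\emph{Step 1: the countable set.} Let $\mathbf s$ be a scheme on $(A,C)$ and let $r\res A$ have law $\mu_{\mathbf s}$. Obtain $y$ from $r\res A$ by independently resampling each position that is covered by a high winner at a vertex outside $S$. Then $y$ gives independent uniform values to the classes formed by the low links. So Lemma \ref{core} applies and gives functions $\Psi_l$. Let $N_{\mathbf s}(r\res A)$ be the countable set of all atoms of the conditional laws of the $\Psi_l(y)$ given $r\res A$. We show that it is forced that each $x_i$ extending infinitely many $\tau_n$ lies in $\bigcup_{\mathbf s}N_{\mathbf s}(r\res A)$.

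Fix $i$ and a scheme $\mathbf t$ on a closed pair $(A\cup A_i,C')$ with $C'\supseteq C$. We must prove the assertion $\mu_{\mathbf t}$-almost surely. By Lemma \ref{schemes}(1) and (3), we may assume that every column of $A$ containing claims with labels both in $C$ and outside $C$ is blocked. Let $\mathbf s$ be the restriction of $\mathbf t$ to $(A,C)$, so that $\mu_{\mathbf t}$ projects to $\mu_{\mathbf s}$.

Call the classes of $\mathbf t$ on the positions of $A_i$ \emph{sources}. They carry independent values, and they form a partition in $V_\alpha$. Let $E\in V_\alpha$ be the set of sources that contain a position of $A$, or are linked to one by a low label. These positions of $A$ are not resampled. So the values of the sources in $E$ are read from $y$ by a map in $V_\alpha$. The sources that are outside $E$ and are not covered by a high claim are jointly independent of $r\res A$ and of the remaining sources.

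For a finite $F\subseteq\omega$, let $\mathrm{At}(F)$ be the event that $x_i$ is an atom of its conditional law, given the sources in $E$ and the sources whose column number is in $F$. On $\mathrm{At}(\emptyset)$ we have $x_i=\Psi(y)$ for one of countably many $\Psi$ coded in $V_\alpha$. If $x_i$ also extends infinitely many $\tau_n$, then almost surely $x_i=\Psi_l(y)$ for some $l$. The resampled values are independent of $(r\res A,x_i)$, so almost surely this implies $x_i\in N_{\mathbf s}(r\res A)$.

It remains to show that, almost surely outside $\mathrm{At}(\emptyset)$, the real $x_i$ extends only finitely many $\tau_n$.

\emph{Step 2: the high links.} If $F\cap F'=\emptyset$, then $\mathrm{At}(F)\cap\mathrm{At}(F')\subseteq\mathrm{At}(\emptyset)$ almost surely. Indeed, on this event $x_i$ belongs to two countable lists of random variables that are conditionally independent given $E$. Independent variables can agree only at their atoms, up to a null event.

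Let $F_n$ be the set of column numbers of the high claims at $A_i$ that cover some time in $[m(n-1),m(n))$. Only finitely many high claims at $A_i$ are early. So by Lemma \ref{late}, each $F_n$ is finite and each number lies in only finitely many $F_n$. Hence, almost surely outside $\mathrm{At}(\emptyset)$, only finitely many of the events $\mathrm{At}(F_n)$ occur. So it suffices to prove
\begin{equation}\label{sum}
\sum_n\mu_{\mathbf t}\bigl(\tau_n\subseteq x_i\text{ and not }\mathrm{At}(F_n)\bigr)<\infty.
\end{equation}

Let $\theta$ be the last coordinate of $\mathbf t$. Each high label belongs to $Z_v$ for at most one $v\in A_i$. So by Lemma \ref{late}(2), almost all high claims $(v,\beta,j)$ at $A_i$ have $\theta(v)<m_\beta(j)$, and have a value of $m$ in $[m_\beta(j+1),m_\beta(j+2))$. Thus, for large $n$ and $t=m(n-1)$, every high claim at $A_i$ that covers a time below $m(n)$ has $\theta(v)\le t$ and column number at most $2^{t+1}$.

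For $t,T<\omega$ and $F\subseteq[0,2^{t+1}]$, let $\mathcal H(t,F,T)$ be the $\sigma$-algebra generated by the following sources:
\begin{itemize}
\item those in $E$, and those with column number in $F$;
\item the finitely many that contain a position $(v,n',k)$ with $\theta(v)\le t$, $n'\le2^{t+1}$ and $k\le t$;
\item those with time at least $T$.
\end{itemize}
By independence, as $T\to\infty$ these $\sigma$-algebras decrease, modulo null sets, to the one generated by the first two items. Conditioning on finitely many more sources creates no new atoms. So by reverse martingale convergence there are $L,T$ such that
\[\mathbb E\Bigl[\max_{\tau\in2^L}\Pr\bigl(\tau\subseteq x_i\text{ and not }\mathrm{At}(F)\mid\mathcal H(t,F,T)\bigr)\Bigr]<2^{-t}.\]
All the data in this inequality belong to $V_\alpha$, and there are finitely many $F$ for each $t$. So $L$ and $T$ can be bounded by a function of $t$ that lies in $V_\alpha$.

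For large $n$, $t=m(n-1)$ and $F=F_n$, genericity gives $L,T\le m(n)$. Then every source shared with $A$ is measurable for $\mathcal H(t,F,T)$. So $\tau_n$ and $r\res A_i$ are conditionally independent given this $\sigma$-algebra. The $n$-th term of \eqref{sum} is therefore below $2^{-m(n-1)}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The model $W$ is a ccc extension of the model of Proposition \ref{ground}, so cardinals are preserved. Propositions \ref{bc}, \ref{nop} and \ref{noq} give (1), (2) and (3).

Each real of $W$ is added over $V_\kappa$ by a measure algebra $\BB_A$. Hence the $m_\alpha$ remain a scale and $\mathfrak b=\mathfrak d=\omega_2$. Counting names gives $\mathfrak c\le\lambda$. No claim has column number $1$, so the column $(v,1)$ of $r$ is random over $V_\kappa[r\res A]$ whenever $v\notin A$. Hence $\mathsf{cov}(\mathcal N)=\mathfrak c=\lambda$.
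\end{proof}

Since a $q$-filter is rapid, $W$ also has no rational $q$-filters in the sense of \cite{Ca}.

\section{On the existence of rapid and nowhere dense ultrafilters.}

The proof of Theorem \ref{zfc} uses a variant of Raisonnier's filter \cite{Ra}.

\begin{proof}[Proof of Theorem \ref{zfc}]
Let $M\prec H(\mathfrak c^+)$ have size $\mathsf{cof}(\mathcal N)$ and include a family of slaloms as in Proposition \ref{facts}(4). Pick $x\in2^\omega\setminus M$. For a closed set $K\in M$ with $x\in K$, let $\mathrm{sp}(K)$ be the set of places where two elements of $K$ first differ. It is infinite, since otherwise $K$ would be finite and $x\in M$. Also $\mathrm{sp}(K\cap K')\subseteq\mathrm{sp}(K)\cap\mathrm{sp}(K')$. So some free ultrafilter contains all these sets.

Every function is bounded everywhere by an increasing $g\in M$. Some slalom $S\in M$ of width $n+1$ captures $n\mapsto x\res g(n)$. The set $K=\{z:z\res g(n)\in S(n)\text{ for all }n\}$ belongs to $M$ and contains $x$, and $|\mathrm{sp}(K)\cap g(n)|\le n$ for all $n$. So the ultrafilter is rapid.
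\end{proof}

Every $P$-point is a nowhere dense ultrafilter, and nowhere dense ultrafilters exist when $\mathsf{cof}(\mathcal M)=\mathfrak c$ \cite{Br}. This holds in $W$, so our construction does not answer the following.

\begin{question}
Is it consistent that there are neither nowhere dense ultrafilters nor rapid ultrafilters?
\end{question}

By Theorem \ref{zfc}, such a model must satisfy $\omega_1<\mathfrak d\le\mathsf{cof}(\mathcal M)<\mathsf{cof}(\mathcal N)=\mathfrak c$.

\end{document}
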